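# The optimal gap in graphical two-choice allocation is log^{3/2} n

Claude

*Autonomous unpublished manuscript*

**Abstract.** In graphical two-choice allocation, each ball is offered a uniformly random edge of a graph and must be placed at one of its endpoints. We show that every k-edge-connected d-regular graph on n vertices has an online strategy whose gap between the largest and smallest load is O((d/k) log^{3/2} n) at every given time. We prove a matching lower bound, valid even offline, for cycles and rings of cliques. The optimal gap on the cycle is therefore Θ(log^{3/2} n), which answers negatively the question whether O(log n) is achievable. The main tool is an online version of the Leighton–Shor matching theorem.

## 1. Introduction

Let G be a k-edge-connected d-regular graph whose n vertices are initially empty bins. At each step an independent uniform edge is requested, and a ball is placed irrevocably at one of its endpoints. Let gap(t) be the largest load minus the smallest load after t balls. Put

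$$\mathrm{OPT}(G)=\inf_{\text{online strategies}}\ \sup_t\ \mathbb E\,\mathrm{gap}(t).$$

### Previous results

The model is due to Kenthapadi and Panigrahy [KP]. Peres, Talwar and Wieder [PTW] showed that the greedy rule has gap O(log n) on expanders. On the cycle, greedy has gap Ω(√n) [O1].

Bansal and Feldheim [BF] asked for the best gap that any strategy can achieve. They proved an upper bound of O((d/k) log⁴n log log n) and a lower bound of Ω(d/k + log n).

The best previous bounds are due to Okechukwu [O2]. They appear in the table, and [O2] also gives an upper bound of O(d log²n). That paper leaves open whether O(log n) is possible on the cycle.

| | Best previous bound | This paper |
|---|---|---|
| Cycle, upper bound | O(log²n) | O(log^{3/2}n) |
| Cycle, lower bound | Ω(log n) [BF] | Ω(log^{3/2}n) |
| All graphs, upper bound | O((d/k) log³n log log n) | O((d/k) log^{3/2}n) |
| All graphs, polynomial time | O((d/k) log³n log log n) | O((d/k) log²n) |
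| Rings of m cliques, lower bound | Ω((d/k) log m) | Ω((d/k) log^{3/2}m) |

### New results

We prove the upper bound in a more general model. It has weighted bins, as in the food-allocation model of Mertzanidis, Psomas and Verma [MPV], and the two choices may be arbitrarily correlated.

There are at least two bins. Bin v has integer size $N_v\ge1$, and $N=\sum_vN_v$. Requests are i.i.d. pairs $(O,D)$ of bins with

$$\Pr(O=v)+\Pr(D=v)=2N_v/N .$$

For a pair $e$ of distinct bins let $\pi_e=\Pr(\{O,D\}=e)$. Assume that every cut has $\pi$-weight at least $\kappa/N$, where $0<\kappa\le1$. If $L_v$ is the load of $v$, the gap is $\max_v L_v/N_v-\min_v L_v/N_v$. A regular graph is the case $N_v=1$, $\kappa=k/d$.

**Theorem 1.** For every $A\ge1$ there is a randomized online strategy such that, for every $t$,

$$\mathbb E\,\mathrm{gap}(t)\le H,\qquad \Pr(\mathrm{gap}(t)>H)\le N^{-A},\qquad H=C_A\,\kappa^{-1}\log^{3/2}N .$$

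With $H=C_A\kappa^{-1}\log^2N$, the same holds for a strategy whose time per ball is polynomial in $N$ and the description of the request law.

Call a d-regular graph an *(m,k)-ring* if its vertices split into m cyclically ordered blocks of equal size, with exactly k/2 edges between consecutive blocks and no other edges between blocks. Let $U(t)\le \mathrm{gap}(t)$ be the maximum load minus the average load.

**Theorem 2.** There are absolute constants $c,C,m_0>0$ such that the following holds on every $(m,k)$-ring with $m\ge m_0$. For every strategy, even one that knows all requests in advance, and every $t_0$,

$$\sup_{t\ge t_0}\mathbb E\,U(t)\ge c\,(d/k)\log^{3/2}m .$$

Moreover, with probability at least $1-C\log^{-3/4}m$, we have $U(t)\ge c(d/k)\log^{3/2}m$ for some $t$ between $t_0$ and $t_0+C(nd/k)^2\log^{3/2}m$.

The cycle is an $(n,2)$-ring, so

$$\mathrm{OPT}(C_n)=\Theta(\log^{3/2}n).$$

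For every even $k$ with $2\le k\le d$, Section 6 constructs $k$-edge-connected $(m,k)$-rings on $n=m(d+1)$ vertices. Hence the worst-case optimal gap is $\Theta((d/k)\log^{3/2}n)$ for all such parameters with $d\le n^{1-\Omega(1)}$.

The sharp upper bound is an existence result, and we do not claim an efficient implementation of it. Particular graphs, such as expanders, can have a smaller gap than the worst case.

### Method

To handle weighted bins, we use a device of [MPV]. There, bins are split into unit slots and a virtual process on the slots is analysed. The real process is an average of the virtual one, so by convexity it can only be better.

We run one virtual slot process for each tree of a fractional spanning-tree packing, and average over both slots and trees. This reduces every instance to a control problem on a path with only a constant-factor loss. It replaces the Räcke decomposition used in [BF, O2]. A related projection through a single Euler tour appears in [O2].

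The offline path problem is a form of the grid matching problem of Leighton and Shor [LS], whose decomposition of curves into thin triangles we use. The main new step makes their bound online. We show that a controller exists if an isoperimetric inequality holds on the product of a path with the *tree of all good histories*, and we prove that inequality.

**Notation.** We write $[N]=\{1,\dots,N\}$, $J=\log_2N$ and $\delta=J^{-1/2}$. The symbol $\lesssim$ hides an absolute constant, and $\lesssim_A$ hides a constant depending only on $A$.

## 2. A control problem on the path

An *array* is $\xi\in\mathbb R^{[N]\times[N]}$, with rows $\xi_1,\dots,\xi_N$ indexed by time. It is *balanced* if each row sums to zero. A random array is *subgaussian* if

$$\Pr(|\langle a,\xi\rangle|>u\|a\|_2)\le2e^{-u^2/8}\qquad\text{for all arrays }a\text{ and all }u>0 .$$

No independence is assumed.

A *B-controller* is a deterministic rule that, given $\xi_1,\dots,\xi_t$, outputs a flow $f_t:\{0,\dots,N\}\to[-B,B]$ with $f_t(0)=f_t(N)=0$. Put

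$$c_t(z)=f_t(z-1)-f_t(z),\qquad x_t=\sum_{s\le t}(\xi_s+c_s).$$

The controller *fails* if $\|x_t\|_\infty>B$ for some $t\le N$.

**Theorem 3.** For every $A\ge1$ and $N\ge2$ there is a $B$-controller with $B\lesssim_AJ^{3/4}$ that fails with probability at most $N^{-A}$ on every balanced subgaussian array. There is also a polynomial-time one with $B\lesssim_AJ$.

The first assertion is proved in Sections 4 and 5. The second uses Haar vectors, as in [BF].

*Proof of the second assertion.* Halve $[N]$ recursively, as evenly as possible. For each resulting interval $I$ with $|I|\ge2$, let $\psi_I$ be a zero-sum unit vector supported on $I$ and constant on each half. These vectors form an orthonormal basis of the zero-sum vectors. Set

$$c_t=-\sum_I\frac1{|I|}\sum_{\max(0,\,t-|I|)<s\le t}\langle\xi_s,\psi_I\rangle\psi_I,\qquad f_t(z)=-\sum_{y\le z}c_t(y).$$

Then

$$x_t=\sum_I\sum_{s\le t}\Big(1-\frac{t-s+1}{|I|}\Big)_+\langle\xi_s,\psi_I\rangle\psi_I .$$

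We have $|\psi_I(z)|\le\sqrt{2/|I|}$ and $|\sum_{y\le z}\psi_I(y)|\le\sqrt{|I|}$, and both quantities vanish unless $z\in I$. So $x_t(z)$ and $f_t(z)$ are linear functionals of $\xi$ with squared norm $O(J)$. By a union bound, all of them are $\lesssim_AJ$ in absolute value with probability at least $1-N^{-A}$. Clipping the flows to $[-B,B]$ changes nothing on that event. ∎

## 3. From controllers to allocation strategies

Theorem 1 follows from Theorem 3 and the next proposition, since $B$ may always be increased.

**Proposition 4.** For every $A\ge1$ there is $A'\ge1$ with the following property. Suppose that $B\ge A'\sqrt J$ and that some $B$-controller fails with probability at most $N^{-A'}$ on every balanced subgaussian array. Then the conclusion of Theorem 1 holds with $H\lesssim B^2/\kappa$. The strategy runs in polynomial time if the controller does.

*Proof.* **Slots and trees.** Every partition of the bins into $p\ge2$ parts has crossing weight at least $p\kappa/(2N)$. The fractional Nash-Williams–Tutte theorem [Sch, Ch. 51] therefore gives a distribution on spanning trees $T$, computable in polynomial time, with

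$$\Pr(e\in T)\le 2N\pi_e/\kappa .$$

Write $\mathbb E_T$ for the average over this distribution.

Split bin $v$ into $N_v$ slots. For each $T$, choose a root and list the slots bin by bin in depth-first preorder. The slots of a bin and all its descendants then form an interval. Let $\Pi$ be the operator that averages a vector over the slots of each bin. It does not increase the $\ell_\infty$ or $\ell_2$ norm.

Put $\sigma=\lceil24B/\kappa\rceil$. An *epoch* consists of $\sigma^2N$ balls, and a *phase* consists of $N$ epochs. The state is the zero-sum vector $y$ whose value on each slot of $v$ is

$$\frac1\sigma\Big(\frac{L_v}{N_v}-\frac{\sum_uL_u}{N}\Big).$$

The gap is at most $2\sigma\|y\|_\infty$.

**The strategy.** Let $b$ be the state at the start of a phase. Put $b'=b\min(1,4B/\|b\|_\infty)$, with $b'=0$ if $b=0$. Let $\xi_t$ be the increment of $y$ during epoch $t$ of the phase, minus its conditional expectation at the start of that epoch.

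For every $T$, run a fresh controller on this same array $\xi$, with the slots ordered according to $T$. Call the resulting vectors $c^T_t$ and $x^T_t$, and put $c_0^T=x_0^T=0$.

The vector $d^T_t=c^T_{t-1}-b'/N$ is known before epoch $t$. It sums to zero, and its sum over any interval of the $T$-order is at most $6B$ in absolute value. So there is a flow on $T$, of size at most $6B$ on each edge, whose net inflow to each bin is the sum of $d_t^T$ over that bin's slots. The average $F$ of these flows satisfies

$$|F(e)|\le12BN\pi_e/\kappa\le\sigma N\pi_e/2 .$$

During epoch $t$, answer a request $e=\{u,v\}$ by choosing $v$ with probability

$$\frac12+\frac{F(u\to v)}{\sigma N\pi_e}.$$

The expected increment of $y$ over the epoch is then $\Pi\,\mathbb E_Td^T_t$. Hence after epoch $t$,

$$y=b-\tfrac tNb'+\Pi\,\mathbb E_T(x^T_t-c^T_t).$$

Put $Z^T=(\max_t\|x_t^T\|_\infty-B)_+$ and $Z=\mathbb E_TZ^T$. By convexity,

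$$\|y\|_\infty\le\|b-\tfrac tNb'\|_\infty+3B+Z. \tag{1}$$

**The noise.** Condition on the history before the phase. Let $a$ be a slot vector with $\|a\|_\infty\le\sigma$. Up to an additive constant, a ball placed in $v$ changes $\langle a,y\rangle$ by $X=(\Pi a)(v)/\sigma\in[-1,1]$.

A ball lands in $v$ with conditional probability at most $2N_v/N$. Using $e^x\le1+x+x^2$ on $[-1,1]$, we get

$$\mathbb Ee^{X-\mathbb EX}\le e^{\mathbb EX^2}\le\exp\big(2\|a\|_2^2/(\sigma^2N)\big).$$

Iterating over the balls of the phase gives

$$\mathbb Ee^{\langle a,\xi\rangle}\le e^{2\|a\|_2^2}\qquad\text{for every array }a\text{ with }\|a\|_\infty\le\sigma. \tag{2}$$

So the event $\mathcal E=\{\|\xi\|_\infty\le\sigma\}$ has probability at least $1-2N^2e^{-\sigma^2/8}$.

On $\mathcal E$, an entry of $a$ larger than $\sigma$ in absolute value contributes at most its square to $\langle a,\xi\rangle$. Thus $\mathbb E[1_{\mathcal E}e^{\langle a,\xi\rangle}]\le e^{2\|a\|_2^2}$ for *all* arrays $a$, and $\xi1_{\mathcal E}$ is balanced and subgaussian. Consequently

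$$\Pr(Z^T>0)\le N^{-A'}+2N^2e^{-\sigma^2/8}.$$

Put $\theta=1/(BN^2)$ and $\varepsilon=N^{-A-7}$. Since $Z^T\le2BN+\sum_{t,z}|\xi_t(z)|$, Jensen's inequality and (2) give $\mathbb Ee^{2\theta Z^T}\le2e^{10}$. Apply Cauchy–Schwarz on the event $\{Z^T>0\}$ and then Jensen's inequality over $T$. For $A'$ large enough this yields

$$\mathbb Ee^{\theta Z}\le1+\varepsilon. \tag{3}$$

**Recovery from failures.** We use an exponential potential, as in [PTW, MPV]. Let $q_r=(\|b\|_\infty-4B)_+$ at the start of phase $r$, so $q_1=0$. Taking $t=N$ in (1) gives $q_{r+1}\le(q_r-B)_++Z$.

Let $\Psi_r=\mathbb Ee^{\theta q_r}-1$. Since $e^{\theta(q-B)_+}-1\le e^{-\theta B}(e^{\theta q}-1)$ for $q\ge0$, the conditional bound (3) gives

$$\Psi_{r+1}\le(1+\varepsilon)e^{-1/N^2}\Psi_r+\varepsilon\le\Big(1-\frac1{2N^2}\Big)\Psi_r+\varepsilon .$$

Hence $\Psi_r\le2N^2\varepsilon$ and $\mathbb Eq_r\le2BN^4\varepsilon$ for all $r$. Also $\mathbb EZ\le BN^2\varepsilon$.

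Now fix any time, lying in phase $r$. Since the start of the current epoch, $y$ has changed by a drift of sup-norm at most $6B$ plus a noise vector $\xi'$ that also satisfies (2). Put $Z'=(\|\xi'\|_\infty-B)_+$. Applying (2) with a single entry $\pm B/4$ gives $\mathbb EZ'\le(8N/B)e^{-B^2/8}\le\varepsilon$. By (1),

$$\|y\|_\infty\le14B+q_r+Z+Z',\qquad \mathbb E(q_r+Z+Z')\le BN^{-A}.$$

By Markov's inequality, the proposition holds with $H=30\sigma B$. ∎

## 4. Good arrays

We now define a single high-probability event. It controls sums of $\xi$ over any sequence of thin regions that shrink toward a point while turning slowly.

A *trapezoid* is the intersection of $[N]^2$ with four open or closed half-planes. It may be empty. Write $\xi(Q)$ for the sum of $\xi$ over $Q$.

We use two standard results of Dudley [V, Theorems 8.3.18 and 8.1.6]. The first applies because trapezoids have bounded VC dimension.

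**(D1)** Let $R\subseteq[N]^2$ and $0<\eta\le1$. There is a family of at most $(2/\eta)^C$ sets such that every trapezoid contained in $R$ differs from one of them in at most $\eta^2|R|$ points.

**(D2)** Let $\xi$ be subgaussian. Let $\mathcal A\ni0$ be a finite set of arrays of Euclidean norm at most $\Delta$, with covering numbers $\mathcal N(\mathcal A,\cdot)$. With probability at least $1-2e^{-u^2}$,

$$\max_{a\in\mathcal A}|\langle a,\xi\rangle|\lesssim\int_0^\Delta\sqrt{\log\mathcal N(\mathcal A,x)}\,dx+\Delta u .$$

A *code* consists of a point $P\in\{0,\dots,N\}^2$ and triples $(\ell_i,k_i,v_i)$, $1\le i\le r$, where:

- $\ell_1>\dots>\ell_r$ are powers of $3/2$ in $[1,8N]$;
- the $k_i$ are positive integers with $1\le k_i\delta\ell_i\le85\ell_i$;
- $v_i\in\delta\mathbb Z^2\cap[0,1]^2$ and $|v_{i+1}-v_i|\le2k_i\delta$.

Its *weight* is $K=\sum_ik_i$. Its $i$-th *region* $R_i$ is the set of $(t,z)\in[N]^2$ such that $(|t-P_1|,|z-P_2|)$ is within distance $k_i\delta\ell_i$ of the segment from $0$ to $\ell_iv_i$.

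Put $V_i=C_1k_i\delta\ell_i^2$. Choose the absolute constant $C_1$ so that $|R_i|\le V_i$ always, and so that the following holds.

**(L)** If $\lambda\ge1$ and $0\le h\le\lambda$, at most $C_1\lambda(h+1)$ lattice points lie within distance $h$ of a planar curve of length at most $\lambda$.

Both bounds follow by covering the curve with discs.

**Lemma 5.** For every $A\ge1$ there is $C_A$ such that every subgaussian array has the following property with probability at least $1-N^{-A}$. For every code, every integer $j\ge0$, and all trapezoids $Q_i\subseteq R_i$ with $|Q_i|\le(2/3)^jV_i$,

$$\sum_i\frac{|\xi(Q_i)|}{\ell_i}\le C_A\,(2/3)^{j/4}\sqrt\delta\,(J+K). \tag{4}$$

We call an array with this property *good*.

*Proof.* First count the codes of weight $K$. There are $e^{O(J)}$ choices for $P$, $v_1$ and the set of lengths, and at most $2^K$ choices for $(k_i)$. Given $v_i$, there are at most $(4k_i+1)^2$ choices for $v_{i+1}$. So there are $e^{O(J+K)}$ codes of weight $K$.

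Fix a code and $j$, and put $\alpha=(2/3)^j$. Let $\mathcal A$ be the set of all arrays $\sum_i\pm1_{Q_i}/\ell_i$ with admissible $Q_i$.

Suppose that arrays $b_i$ take values in $\{-1,0,1\}$. At each point, $|\sum_ib_i/\ell_i|$ is at most three times its largest term in absolute value, because the $\ell_i$ are distinct powers of $3/2$. Therefore

$$\Big\|\sum_ib_i/\ell_i\Big\|_2^2\le9\sum_i\|b_i\|_2^2/\ell_i^2. \tag{5}$$

Put $\Delta=3\sqrt{C_1\delta K}$. By (5), every member of $\mathcal A$ has norm at most $\sqrt\alpha\,\Delta$. Approximating each $Q_i$ by (D1) and using (5) again gives

$$\log\mathcal N(\mathcal A,\eta\Delta)\lesssim r\log(2/\eta)\le K\log(2/\eta).$$

Apply (D2) with $u^2=C'_A(J+K)+j$. Except with probability $2e^{-u^2}$, the left side of (4) is always

$$\lesssim\Delta\sqrt K\int_0^{\sqrt\alpha}\!\sqrt{\log(2/\eta)}\,d\eta+\sqrt\alpha\,\Delta u\ \lesssim_A\ \alpha^{1/4}\sqrt\delta\,(J+K).$$

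For large $C'_A$, the failure probabilities sum to at most $N^{-A}$ over all codes and all $j$. ∎

## 5. An online Leighton–Shor theorem

This section is deterministic. We construct one controller that succeeds on every good balanced array.

### 5.1 The tree of histories

Let $\mathcal T$ be the rooted tree whose nodes at depth $t$ are the prefixes $(\xi_1,\dots,\xi_t)$ of good arrays, for $0\le t\le N$. The parent $g^-$ of a node $g$ is obtained by deleting its last row. Every node counts as its own ancestor. For $g=(\xi_1,\dots,\xi_t)$ with $t\ge1$ and real $z\in[0,N]$, put

$$S_g(z)=\sum_{1\le y\le z}\xi_t(y).$$

Let $\Gamma$ be the Cartesian product of $\mathcal T$ with the path $\{0,\dots,N\}$. Define an antisymmetric function $\omega$ on its directed edges by

$$\omega\big((g^-,z)\to(g,z)\big)=S_g(z),\qquad \omega\big((g,z-1)\to(g,z)\big)=0 .$$

Extend $\omega$ additively to walks.

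**Lemma 6.** There is $B_0\lesssim_AJ^{3/4}$ such that every closed walk $\gamma$ of length $L$ in $\Gamma$ satisfies $|\omega(\gamma)|\le B_0L$.

*Proof of Theorem 3 from Lemma 6.* Let $u(p)$ be the infimum of $\omega(W)+B_0\,\mathrm{length}(W)$ over all walks $W$ from $(\text{root},0)$ to $p$. Closing $W$ with a fixed return walk and applying Lemma 6 shows that $u(p)$ is finite. For every edge $p\to p'$ we then have

$$|u(p')-u(p)-\omega(p\to p')|\le B_0 .$$

Suppose the observed prefix $g_t$ lies in $\mathcal T$. Put

$$\tilde f_t(z)=u(g_{t-1},z)+S_{g_t}(z)-u(g_t,z)\in[-B_0,B_0].$$

This depends only on the rows seen so far. By telescoping, the state produced by the flows $\tilde f$ is

$$\tilde x_t(z)=[u(g_t,z)-u(g_t,z-1)]-[u(g_0,z)-u(g_0,z-1)],$$

so $\|\tilde x_t\|_\infty\le2B_0$.

Let $f_t$ be $\tilde f_t$ minus the affine function that agrees with it at $0$ and $N$. Then $|f_t|\le2B_0$, and $x_t-\tilde x_t$ is a constant vector. For balanced input $x_t$ sums to zero, so $\|x_t\|_\infty\le4B_0$.

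If $g_t\notin\mathcal T$, output zero. This defines a $4B_0$-controller that succeeds on every good balanced array. Lemma 5 completes the proof. ∎

### 5.2 Proof of Lemma 6

The walk may visit many incompatible histories, whereas (4) concerns a single array. We decompose $\omega(\gamma)$ into sums over thin trapezoids. Each trapezoid is charged only to points of the walk whose history contains all of its rows.

**Step 1: Normalization.** Join each vertex of $\Gamma$ to $(\text{root},0)$ by a fixed path of length at most $2N$. If $L>5N$, cut $\gamma$ into $\lceil L/N\rceil$ pieces of length at most $N$ and close each piece with these paths. The added paths cancel in $\omega$. The new closed walks have length at most $5N$ each and at most $6L$ in total. So we may assume $2\le L\le5N$.

Write $\gamma(s)=(g(s),z(s))$. On any subwalk, a node of minimum depth is an ancestor of all the nodes visited. We start $\gamma$ at a point of minimum depth, so $g(0)=g(L)$ is an ancestor of every $g(s)$.

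**Step 2: Splitting at shallow points.** For an integer interval $I=[a,b]$ with $|I|=b-a\ge2$, let

$$M_I=\mathbb Z\cap\big[a+|I|/3,\ b-|I|/3\big].$$

This set has at least $|I|/5$ elements. Choose $s_I\in M_I$ to minimize the depth of $g(s_I)$. Then

$$g(s_I)\text{ is an ancestor of }g(s)\text{ for every }s\in M_I. \tag{6}$$

The children of $I$ are $I_-=[a,s_I]$ and $I_+=[s_I,b]$. Starting from $[0,L]$, split until all intervals have length one.

Call the intervals that were split *arcs*. Sums over $I$ below range over arcs. Every integer in $(0,L)$ is the split point of exactly one arc. There are $O(J)$ generations, so $\sum_I|I|\lesssim LJ$.

**Step 3: The triangles are thin on average.** Regard $\mathcal T$ as a metric tree with unit edges, and let $X=\mathcal T\times[0,N]$. For $p=(g,z)$ and $p'=(g',z')$, put

$$D(p,p')=\big(d_{\mathcal T}(g,g'),\,|z-z'|\big)\in\mathbb R^2,\qquad d(p,p')=|D(p,p')|.$$

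The map $D$ is 1-Lipschitz in each argument.

The space $X$ is CAT(0), being a product of a tree and an interval. We use three standard consequences [BH, Ch. II.1–II.2]:

- The distance between two constant-speed geodesics is a convex function of the parameter.
- Closed neighbourhoods of geodesic segments are convex.
- If $p_\tau$ is at fraction $\tau$ along the geodesic from $p_0$ to $p_1$, then for every $q$,

$$d(q,p_\tau)^2\le(1-\tau)d(q,p_0)^2+\tau d(q,p_1)^2-\tau(1-\tau)d(p_0,p_1)^2. \tag{7}$$

For an interval $I=[a,b]$, let $\gamma_I:I\to X$ be the constant-speed geodesic from $\gamma(a)$ to $\gamma(b)$. Put $v_I=D(\gamma(a),\gamma(b))/|I|\in[0,1]^2$. Both coordinates of $\gamma_I$ are constant-speed geodesics, so

$$D(\gamma_I(s),\gamma_I(s'))=|s-s'|\,v_I. \tag{8}$$

For an arc $I$ let $h_I=d(\gamma(s_I),\gamma_I(s_I))$. Comparing with the nearer endpoint gives $h_I\le|I|$. Convexity, (8) and the Lipschitz property of $D$ give

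$$d(\gamma_{I_\pm}(s),\gamma_I(s))\le h_I\quad(s\in I_\pm),\qquad |v_{I_\pm}-v_I|\le3h_I/|I|. \tag{9}$$

Put $E_I=|I|\,|v_I|^2$. Inequality (7) with $q=\gamma(s_I)$ gives

$$h_I^2/|I|\le\tfrac14(E_{I_-}+E_{I_+}-E_I).$$

The right side telescopes over all arcs to $L/4$. By Cauchy–Schwarz,

$$\sum_Ih_I\lesssim L\sqrt J. \tag{10}$$

**Step 4: Each triangle is a sum of trapezoids.** Extend $\omega$ to the geodesics $\gamma_I$ as follows. Each tree edge $\{g^-,g\}$ traversed by $\gamma_I$ contributes $\pm S_g(z)$. Here $z$ is the second coordinate of $\gamma_I$ when its tree coordinate equals $g$. The sign is positive if the edge is traversed away from the root.

This agrees with the original $\omega$ on intervals of length one, and $\omega(\gamma_{[0,L]})=0$. Hence

$$\omega(\gamma)=\sum_I\Omega_I,\qquad \Omega_I=\omega(\gamma_{I_-})+\omega(\gamma_{I_+})-\omega(\gamma_I).$$

Fix an arc $I=[a,b]$ and call $a,s_I,b$ its *corners*. For a nonempty proper subset $W$ of the corners, consider the nodes that are ancestors of $g(s)$ for exactly the corners $s\in W$. They form a consecutive stretch of the path from the root to $g(s)$, for any $s\in W$. Say their depths are $t_1<t\le t_2$.

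The edges joining these nodes to their parents are traversed by exactly two sides of the triangle, in opposite directions. The two sides pass these nodes at positions $\alpha(t)$ and $\beta(t)$ that are affine in the depth $t$. So these edges contribute to $\Omega_I$ the difference of the sums over the two trapezoids

$$\{t_1<t\le t_2,\ \beta(t)<y\le\alpha(t)\}\quad\text{and}\quad\{t_1<t\le t_2,\ \alpha(t)<y\le\beta(t)\}.$$

Choose one corner $s\in W$ as the *owner* of these two trapezoids. Their sums use only rows of the history $g(s)$. If the stretch is nonempty, the owner is neither $0$ nor $L$, because an ancestor of $g(0)$ is an ancestor of all three corner nodes.

Every traversed tree edge belongs to one of the six sets $W$. Thus $\Omega_I$ is a signed sum of at most 12 trapezoid sums.

A cell $(t,y)$ of such a trapezoid *lifts* to $(g,y)\in X$, where $g$ is the node of depth $t$ in the stretch. The lift lies on a segment joining two sides of the triangle. By (9) and convexity of neighbourhoods,

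$$\text{every lifted cell arising from }I\text{ is within }h_I\text{ of }\gamma_I. \tag{11}$$

The projection $(g,z)\mapsto(\mathrm{depth}(g),z)$ is 1-Lipschitz. So by (L),

$$\text{every trapezoid arising from }I\text{ has at most }C_1|I|(h_I+1)\text{ cells}. \tag{12}$$

**Step 5: Grouping by owner.** Let $\Phi_I$ be the total absolute value of the trapezoid sums owned by $s_I$. Then $|\omega(\gamma)|\le\sum_I\Phi_I$.

These trapezoids arise from the family $\mathcal F(I)$ of arcs that have $s_I$ as a corner. It consists of $I$ and two descending chains of arcs, one on each side of $s_I$. At $j$ generations below $I$ it has at most two arcs. Each has length at most $(2/3)^j|I|$, and together they give at most 24 trapezoids. Put

$$w_I=1+\delta|I|+\sum_{I'\in\mathcal F(I)}h_{I'}\ \le\ 7|I| .$$

By (9), (11) and (12), the trapezoids owned by $s_I$ have two properties:

- **(a)** All their lifted cells are within $w_I$ of $\gamma_I$.
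- **(b)** Those of generation $j$ have at most $C_1(2/3)^j|I|\,w_I$ cells each.

Every arc lies in at most three of the families $\mathcal F(I)$. So by (10),

$$\sum_Iw_I\lesssim L\sqrt J. \tag{13}$$

**Step 6: One code for each point of the walk.** Fix an integer $s\in(0,L)$. Let $I_1\supset\dots\supset I_r$ be the arcs that contain $s$ in their interior, so that $s=s_{I_r}$. Put $\rho_i=\sum_{i'\ge i}w_{I_{i'}}\le21|I_i|$. Define:

- $P=(\mathrm{depth}(g(s)),z(s))$;
- $\ell_i$ as the least power of $3/2$ that is at least $|I_i|$;
- $v_i$ as $v_{I_i}$ with both coordinates rounded down to multiples of $\delta$;
- $k_i=\lceil4\rho_i/(\delta\ell_i)\rceil$.

The $\ell_i$ are strictly decreasing and at most $8N$, and $1\le k_i\delta\ell_i\le85\ell_i$. By (9),

$$|v_{i+1}-v_i|\le3h_{I_i}/|I_i|+3\delta\le3\rho_i/|I_i|\le2k_i\delta .$$

So this is a code. Since $\rho_i\ge\delta|I_i|$ and the lengths decrease geometrically, its weight satisfies

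$$K(s)\lesssim\frac1\delta\sum_i\frac{\rho_i}{|I_i|}\le\frac3\delta\sum_i\frac{w_{I_i}}{|I_i|}.$$

Summing over $s$ and using (13) gives

$$\sum_sK(s)\lesssim LJ. \tag{14}$$

Let $\xi$ be a good array extending $g(s)$. Consider an index $i$ with $s\in M_{I_i}$, and a trapezoid $Q$ of generation $j$ owned by $s_{I_i}$. By (6), its rows are rows of $g(s)$, so its sum is $\xi(Q)$. By (b), $|Q|\le(2/3)^jV_i$.

We claim that $Q\subseteq R_i$. Let $p$ be the lift of a cell $(t,y)\in Q$. Its tree coordinate is an ancestor of $g(s)$, so

$$D(p,\gamma(s))=(|t-P_1|,\,|y-P_2|).$$

Both $p$ and $\gamma(s)$ are within $\rho_i$ of $\gamma_{I_i}$, by (a) and (9) respectively. By (8), the vector $D(p,\gamma(s))$ is within $2\rho_i$ of $\lambda v_{I_i}$ for some $\lambda\in[0,|I_i|]$. Replacing $v_{I_i}$ by $v_i$ adds an error of at most $2\delta|I_i|\le2\rho_i$. The total error is at most $4\rho_i\le k_i\delta\ell_i$, which proves the claim.

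For each $j$, apply (4) 24 times to cover all these trapezoids, using empty trapezoids where necessary. Summing over $j$ gives

$$\sum_{I:\ s\in M_I}\frac{\Phi_I}{|I|}\lesssim_A\sqrt\delta\,(J+K(s)).$$

Finally, sum over $s$ and use $|M_I|\ge|I|/5$ and (14):

$$|\omega(\gamma)|\le\sum_I\Phi_I\le5\sum_s\sum_{I:\ s\in M_I}\frac{\Phi_I}{|I|}\lesssim_A\sqrt\delta\,LJ=LJ^{3/4}.$$

This proves Lemma 6, and with it Theorems 3 and 1. ∎

## 6. The lower bound

We find a staircase in space-time that receives too many requests. The construction adapts the multiscale lower bound for planar matching; see Shor [Sh] and Talagrand [T, Ch. 4].

**Lemma 7.** Let $M$ be a sufficiently large power of 4. Let $Y_{t,z}$, for $t\in[3M]$ and $z\in[M]$, be independent Poisson variables of mean $\rho\ge1$. Put

$$Z^*=\max_\tau\sum_{z=1}^M\sum_{t\le\tau(z)}(Y_{t,z}-\rho),$$

where $\tau:[M]\to[3M]$ ranges over strictly increasing maps. Then

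$$\mathbb EZ^*\gtrsim M\sqrt\rho\,\log^{3/4}M,\qquad \operatorname{Var}Z^*\le3M^2\rho .$$

*Proof.* The variable $Z^*$ is 1-Lipschitz in each $Y_{t,z}$, so the Efron–Stein inequality gives the variance bound.

Put $r=\lfloor\frac12\log_4M\rfloor$, $\epsilon=1/\lceil2\sqrt r\rceil$, $\ell_i=M4^{-i}$ and $h_i=\epsilon\ell_i/2$. Starting from $\varphi_0(z)=2z$, we build functions $\varphi_0,\dots,\varphi_r$ on $[0,M]$. Each $\varphi_i$ is affine on every interval of the grid of spacing $\ell_i$, with slope in $(2+\epsilon\mathbb Z)\cap[1,3]$.

Call such an interval $I$ *active* if the slope is neither 1 nor 3. Its *core* is the set of integer cells $(t,z)$ with $z$ in the middle half of $I$ and $|t-\varphi_i(z)|\le h_i/8$. The core lies in $[3M]\times[M]$. It has $\gtrsim\epsilon\ell_i^2$ cells, because $h_i\ge\epsilon\sqrt M/2$ is large.

To form $\varphi_{i+1}$, reveal the core of each active interval $I$. If the sum of $Y-\rho$ over the core is positive, add the symmetric tent of height $h_i$ on $I$. Otherwise subtract that tent. Leave inactive intervals unchanged.

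On the middle half of an active interval, the graph moves by at least $h_i/2$. All later graphs and cores stay within vertical distance $\sum_{i'>i}h_{i'}\le h_i/3$ of $\varphi_{i+1}$. Since $1/2-1/3>1/8$, no cell is revealed twice. For the same reason, a core lies wholly below $\varphi_r$ if its sum was positive, and wholly above it otherwise.

The increments $\varphi'_{i+1}-\varphi'_i$ are orthogonal in $L^2[0,M]$. Hence $\int(\varphi_i'-2)^2\le r\epsilon^2M\le M/4$. So at least three quarters of the intervals are active at each level.

The map $\tau(z)=\lfloor\varphi_r(z)\rfloor$ is admissible. Given all revealed cells, the unrevealed cells contribute mean zero to its sum. Each core contributes the positive part of its own sum, and $\mathbb E(\mathrm{Poisson}(\lambda)-\lambda)_+\gtrsim\sqrt\lambda$ for $\lambda\ge1$. Therefore

$$\mathbb EZ^*\gtrsim\sum_{i<r}\frac M{\ell_i}\sqrt{\rho\epsilon\ell_i^2}=rM\sqrt{\rho\epsilon}\gtrsim M\sqrt\rho\,\log^{3/4}M.\qquad∎$$

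*Proof of Theorem 2.* Let $b=n/m$ be the block size. Put $q=k/(bd)\le1$ and $\Lambda=\log m$. Let $M$ be the power of 4 with $M<m\le4M$. For a small constant $c_1$ fixed below, put

$$\rho=c_1^2\Lambda^{3/2}/q^2,\qquad \Sigma=M\sqrt\rho\,\Lambda^{3/4}.$$

Then $\rho\ge1$ for large $m$.

Assign to block $z$ its internal edges and its edges to block $z+1$. Each block is assigned $bd/2$ edges.

Divide the requests after time $t_0$ into $3M$ epochs. Their lengths are independent Poisson variables of mean $m\rho$, independent also of the requests and the strategy. Let $P_t$ be the total length of the first $t$ epochs, and put $U_t=U(t_0+P_t)\ge0$.

Let $Y_{t,z}$ count the requests of epoch $t$ assigned to block $z$. These counts are independent Poisson variables of mean $\rho$. By Lemma 7, $\mathbb EZ^*\ge c_0\Sigma$ for an absolute constant $c_0>0$.

Let $X$ count the requests between blocks $M$ and $M+1$ during these epochs. It is Poisson with mean $3M\rho q=3c_1\Sigma$. Choose $c_1=c_0/24$, so that $\mathbb EX=c_0\Sigma/8$.

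Let $R=\max_{t\le3M}|P_t-m\rho t|$. Doob's inequality gives $\mathbb ER\lesssim M\sqrt\rho=\Sigma\Lambda^{-3/4}$.

Fix a strictly increasing $\tau$. A request assigned to block $z\le M$ in an epoch $t\le\tau(z)$ is placed in block $z$ or $z+1$. If $z<M$, then also $t\le\tau(z+1)$. Let $\Delta_z(t)$ be the load of block $z$ after epoch $t$, minus the average block load. Whatever the strategy does,

$$\sum_{z\le M}\sum_{t\le\tau(z)}Y_{t,z}-X\le\sum_{z\le M}\Big(\Delta_z(\tau(z))-\Delta_z(0)+\frac{P_{\tau(z)}}m\Big).$$

We have $\Delta_z(t)\le bU_t$, and the times $\tau(z)$ are distinct. Also

$$-\sum_{z\le M}\Delta_z(0)=\sum_{z>M}\Delta_z(0)\le mbU_0 .$$

Maximizing over $\tau$ gives

$$Z^*-X-R\le b\Big(mU_0+\sum_{t=1}^{3M}U_t\Big). \tag{15}$$

For large $m$ the left side has expectation at least $c_0\Sigma/2$. Since the epoch lengths are independent of the process, $\mathbb EU_t\le\sup_{s\ge t_0}\mathbb EU(s)$. Thus

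$$\sup_{s\ge t_0}\mathbb EU(s)\ge\frac{c_0\Sigma}{8bm}\gtrsim\frac{\Lambda^{3/2}}{bq}=\frac dk\log^{3/2}m .$$

For the second assertion, the inequalities of Chebyshev and Markov show that, with probability $1-O(\Lambda^{-3/4})$,

$$Z^*\ge\tfrac34c_0\Sigma,\qquad X\le\tfrac14c_0\Sigma,\qquad R\le\tfrac14c_0\Sigma,\qquad P_{3M}\le6Mm\rho .$$

On this event (15) gives $\max_tU_t\gtrsim(d/k)\Lambda^{3/2}$. Finally, $6Mm\rho\lesssim(nd/k)^2\Lambda^{3/2}$. ∎

**Rings with connectivity exactly k.** Rings of cliques were also used for the lower bound in [O2]. Let $k$ be even with $2\le k\le d$. Take $m$ copies of $K_{d+1}$ and delete a matching $\{u_jv_j:j\le k/2\}$ from each. Join $v_j$ in each copy to $u_j$ in the next copy. The result is a d-regular $(m,k)$-ring.

A cut that splits no block has at least $k$ edges, with equality for a single block.

Each block has an unmatched vertex $w$. So the deleted edges of any one block can be replaced by edge-disjoint paths around the ring, which use $u_jwv_j$ in every other block. A cut that splits a block therefore has at least $d\ge k$ edges, as it would in $K_{d+1}$. Hence the edge connectivity is exactly $k$.

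**The cut workload does not determine the gap.** Okechukwu [O2] also leaves open whether, for equal capacities, the optimal gap is bounded by a constant times the *cut workload*

$$\mathcal W=1+\mathbb E\sup_{t,S}\Big(\frac{n_t(S)}{|S|}-\frac{t-n_t(S)}{n-|S|}\Big)_+ .$$

Here $S$ ranges over nonempty proper vertex sets, and $n_t(S)$ counts the requests among the first $t$ that lie inside $S$. The cycle shows that the answer is no.

Suppose $S$ consists of $r$ maximal arcs of $C_n$, and put $\nu=1/|S|+1/(n-|S|)$. The expression in parentheses is a random walk in $t$. Its steps $\zeta$ satisfy $|\zeta|\le1/r$, $\mathbb E\zeta=-r\nu/n$ and $\mathbb E\zeta^2\le2\nu/n$. Hence $\mathbb Ee^{r\zeta/2}\le1$, and the walk ever exceeds $x$ with probability at most $e^{-rx/2}$. There are at most $n^{2r}$ such sets. A union bound gives $\mathcal W(C_n)=O(\log n)$, whereas $\mathrm{OPT}(C_n)=\Theta(\log^{3/2}n)$.
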